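\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\HP}{\mathbb HP}
\newcommand{\BB}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\Pos}{\mathcal P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\newcommand{\MSpin}{\mathrm{MSpin}}

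\begin{document}

\title{Equivariant geometric KO-homology and positive scalar curvature for finite group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finite group $G$ and a $G$-CW-complex $X$, we describe the equivariant KO-homology of $X$ by closed $G$-spin manifolds mapping to $X$, without coefficient bundles. The relations are bordism, the vanishing of bundles of quaternionic projective spaces, and periodicity with respect to an equivariant Bott manifold. We deduce an equivariant version of the stable Gromov--Lawson--Rosenberg conjecture whenever the Baum--Connes assembly map of the orbifold fundamental group is injective. In particular, the equivariant Dirac index of a simply connected closed $G$-spin manifold vanishes if and only if its product with some power of the equivariant Bott manifold has an invariant metric of positive scalar curvature.
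\end{abstract}

\section{Introduction}

A geometric model of K-homology turns the vanishing of an index into a statement about manifolds. The best known model is that of Baum and Douglas \cite{BD}, with cycles $(M,E,f)$. Its agreement with Kasparov's analytic theory is proved in \cite{BHS}. It was extended to proper actions of discrete groups in \cite{BHS2}, and to compact Lie groups by Baum, Oyono-Oyono, Schick and Walter \cite{BOSW}. Emerson and Meyer \cite{EM} treat the bivariant case.

These models do not produce metrics of positive scalar curvature, because the Lichnerowicz argument applies neither to an arbitrary coefficient bundle $E$ nor to a vector bundle modification. For that purpose one needs a model without bundles. In the absence of a group, such models go back to Conner and Floyd \cite{CF} and to Hopkins and Hovey \cite{HH}. Kreck and Stolz \cite{KS}, building on \cite{St}, showed that KO-homology is spin bordism modulo $\HP^2$-bundles, with a Bott manifold inverted. This is the basis of the stable Gromov--Lawson--Rosenberg conjecture, proved for finite fundamental groups by Rosenberg and Stolz \cite{RS} and for groups with injective assembly map by Stolz \cite{St2}.

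Less is known in the presence of a group. Costenoble \cite{Co} proved a Conner--Floyd theorem for equivariant unitary bordism. Invariant metrics of positive scalar curvature always exist for effective actions of compact groups with non-abelian identity component \cite{LY}, and Wiemeler \cite{Wi} has existence theorems for circle actions up to powers of $2$. For finite groups, the question whether the equivariant index is the only obstruction goes back to B\'erard Bergery \cite{BB} and to Rosenberg and Weinberger \cite{RW}. Hanke \cite{Ha} proved the necessary bordism principle. As he points out, it is difficult to apply, since geometric generators of equivariant bordism groups are rarely known.

Here we construct a model without bundles for every finite group $G$. Our main result, Theorem \ref{theo:main}, is that equivariant KO-homology is obtained from geometric $G$-spin bordism by dividing out bundles of quaternionic projective spaces and inverting the manifold $\BB=B\times\prod_{g\in G}B$, where $B$ is a Bott manifold and $G$ permutes the factors. The statement is integral, and there is no condition on the isotropy groups. In Theorem \ref{theo:psc} we deduce that, for a closed connected $G$-spin manifold $M$, some product $M\times\BB^k$ has an invariant metric of positive scalar curvature if and only if the equivariant higher index of $M$ vanishes, provided the relevant assembly map is injective. This proviso always holds if $\pi_1(M)$ is finite.

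We do not compute any equivariant bordism group. From \cite{St,KS} we use only the case of the trivial group and a point. In Section \ref{sec:analytic} we construct a multiplicative right inverse of the index map. As in \cite{CF}, it is given by a first Pontryagin class, and we derive its properties from identities for projective bundles. In Section \ref{sec:thom} we show that it preserves Thom classes, which implies that it is onto. Section \ref{sec:psc} contains the application. Three technical proofs are postponed to the appendices.

\section{Equivariant geometric KO-homology}

Let $G$ be a finite group. Maps and bundles are $G$-equivariant, and we may assume that bundles have constant rank. A \emph{finite complex} is a compact $G$-space of the homotopy type of a finite $G$-CW-complex. A \emph{$G$-spin structure} is a spin structure together with a lift of the action. Actions need not be effective. We write $\Omega^G_*(X)$ for the bordism groups of closed $G$-spin manifolds with a map to $X$.

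Fix a closed simply connected spin $8$-manifold $B$ with $\hat A(B)=1$ and Euler characteristic $0$. To obtain one, start with $\hat A$-genus $1$ and signature $0$, and take connected sums with copies of $S^3\times S^5$ or $S^4\times S^4$.

\begin{definition}
The \emph{equivariant Bott manifold} is $\BB=\BB_G=B\times\prod_{g\in G}B$. The group fixes the first factor and permutes the others. It acts on the spinors by the corresponding permutations of the graded tensor product.
\end{definition}

\begin{lemma}\label{lem:bott}
\begin{enumerate}[\rm(i)]
\item The equivariant index of $\BB$ is $1\in RO(G)$.
\item $T\BB$ contains the product bundle with fibre $\R[G]$.
\item The fixed set of each $g\ne1$ has codimension at least $8$ in $\BB$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel of the Dirac operator is a graded tensor power of a space of superdimension $1$. The supertrace of a permutation is the product over its cycles of this superdimension, which proves (i). For (ii), put the same nowhere vanishing vector field on each factor. Assertion (iii) is clear.
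\end{proof}

\begin{definition}
Let $(K,n)$ be either $(\Sp(n+1),n)$ with $n\ge1$, or $(\PSp(3),2)$. Then $\HP^n$ is a $K$-spin manifold with an invariant metric of positive scalar curvature. A \emph{projective bundle} over a $G$-space $Z$ is a bundle $\pi\colon P\times_K\HP^n\to Z$, where $P$ is a $G$-equivariant principal $K$-bundle. If $Z$ is a $G$-spin manifold, so is the total space.
\end{definition}

\begin{definition}\label{def:geom}
A \emph{cycle} for a $G$-CW-complex $X$ is a triple $(M,f,k)$, where $M$ is a closed $G$-spin manifold, $f\colon M\to X$ is a map, and $k\ge0$ is an integer. Its degree is $\dim M-k\dim\BB$. We impose three relations.
\begin{enumerate}
\item \textbf{Bordism.} For fixed $k$, disjoint union is addition and boundaries are zero.
\item \textbf{Projective bundles.} If $\pi\colon N\to M$ is a projective bundle, then $(N,f\circ\pi,k)$ is zero.
\item \textbf{Periodicity.} $(M,f,k)\sim(M\times\BB,f\circ\pr_M,k+1)$.
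\end{enumerate}
The resulting graded group is denoted $KO^{G,geom}_*(X)$. Thus
\[
KO^{G,geom}_*(X)=\bigl(\Omega^G_*(X)/T^G_*(X)\bigr)[\BB^{-1}],
\]
where $T^G_*(X)$ is generated by the classes $[N,f\circ\pi]$ of the second relation.
\end{definition}

\subsection{Homotopical bordism}

We need Euler classes and Gysin maps for these groups. Let $\MSpin_G$ be the Thom spectrum of the universal $G$-spin bundles, constructed as in \cite{tD} and indexed on the representations $\HH[G]^m$. We refer to \cite{May} for equivariant stable homotopy theory. The associated theory is multiplicative and has Thom classes $U_W$ and Thom isomorphisms for all $G$-spin bundles $W$. For a finite $G$-spectrum $X$ with dual $DX$, put
\[
A_*(X)=\MSpin^G_*(X)[\BB^{-1}],\qquad A^*(X)=A_{-*}(DX).
\]
As usual, an unbased space is given a disjoint base point. The following is proved in Appendix \ref{app:trans}.

\begin{proposition}\label{prop:PT}
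For every finite complex $X$, the Pontryagin--Thom construction gives an isomorphism $\Omega^G_*(X)[\BB^{-1}]\to A_*(X)$.
\end{proposition}

\begin{definition}
Let $J_*(X)\subset A_*(X)$ be generated by the slant products $\pi_!(1)\backslash z$, where $\pi$ is a projective bundle over a finite complex $Z$ and $z\in A_*(Z_+\wedge X)$. Put $Q_*(X)=A_*(X)/J_*(X)$ and $Q^*(X)=Q_{-*}(DX)$.
\end{definition}

\begin{lemma}\label{lem:Q}
\begin{enumerate}[\rm(i)]
\item For a finite complex $X$ we have $Q_*(X)=KO^{G,geom}_*(X)$.
\item Stable maps, products, Thom isomorphisms and Gysin maps pass from $A$ to $Q$.
\item If $\pi$ is a projective bundle over a finite complex $Z$, then $\pi_!(1)=0$ in $Q^*(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{prop:PT}, a class $z\in A_*(Z\times X)$ is represented by a manifold, up to a power of $\BB$. Then $\pi_!(1)\backslash z$ is represented by the total space of the pulled back bundle. This gives (i).

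By construction, $J$ is preserved by stable maps and by external products with arbitrary classes. By duality, a transformation $A^*(Z\wedge X)\to A^*(Z'\wedge X)$ which is natural in $X$ and commutes with external products is the product with a class in $A^*(Z'\wedge DZ)$, followed by a stable map. This applies to Gysin maps, Thom isomorphisms and their inverses, and gives (ii).

For (iii), take $X=DZ_+$ and let $z$ be the duality class.
\end{proof}

We do not yet know that $Q$ has long exact sequences. Exactness will be used only for $A$ and for KO-theory.

\section{Equivariant analytic KO-homology}\label{sec:analytic}

For a finite $G$-CW-complex, let $KO^G_*(X)=KKO^G_*(C(X;\R),\R)$. For a general $G$-CW-complex, take the colimit over finite subcomplexes. By Poincar\'e duality and the index theorem \cite{Ka}, this is the homology theory of the ring spectrum $KO_G$, and the Dirac class of a closed $G$-spin manifold is its fundamental class for the Atiyah--Bott--Shapiro Thom classes. These Thom classes define a multiplicative transformation $\alpha$ from $\MSpin_G$-theory to $KO_G$-theory.

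Let $b=\alpha(B)\in KO^{-8}(pt)$ be the Bott class. By Lemma \ref{lem:bott}, $\alpha(\BB)=b^{|G|+1}$, so $\alpha$ extends to $A$. For a projective bundle, $\alpha(\pi_!1)$ is pulled back from the $K$-equivariant index of $\HP^n$, which vanishes by the Lichnerowicz formula. Hence $\alpha$ factors through $Q$. On cycles,
\[
\alpha\colon KO^{G,geom}_*(X)\to KO^G_*(X);\qquad [M,f,k]\mapsto b^{-k(|G|+1)}f_*[M].
\]

We use the following result of Stolz \cite{St} and Kreck--Stolz \cite{KS}: a closed spin manifold whose index in $KO_*(pt)$ vanishes is spin bordant to the total space of an $\HP^2$-bundle with structure group $\PSp(3)$ over a closed spin manifold. Now $B$ is invertible in $Q^*(pt)$, being a factor of $\BB$. Giving a manifold the trivial action therefore defines a ring homomorphism
\[
\iota\colon KO^*(pt)\to Q^*(pt).
\]

\subsection{Quaternionic line bundles}

In this subsection, all bundles live over a finite complex $Z$, and we omit pullbacks from the notation.

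For quaternionic bundles $E,E'$, let $\Hom(E,E')$ be the real bundle of $\HH$-linear maps. Symplectic groups are simply connected, so an orientation of $\Hom(\HH,\HH)$ determines $G$-spin structures on all these bundles, compatibly with direct sums. We write $e(E,E')$ for the Euler class, in $A$ or in $Q$. For a quaternionic line bundle $L$, put $x(L)=e(L,\HH)$.

We identify $KO^4_G(Z)$ with the Grothendieck group of quaternionic bundles, in such a way that complexification is the forgetful map. We choose the orientation so that $\alpha(x(L))=[L]-[\HH]$.

Let $\pi\colon P(E)\to Z$ be the bundle of lines in $E$, with tautological line bundle $L$. Its vertical tangent bundle is $\Hom(L,E/L)$, and it is a projective bundle if $\rk E\ge2$. We use two standard facts.
\begin{enumerate}[(P1)]
\item The subbundle $i\colon P(E)\to P(E\oplus E')$ is the fibrewise transverse zero set of a section of $\Hom(L,E')$. Hence $i_!(1)=e(L,E')$.
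\item If $L_0$ is a line bundle, then $P(E\oplus L_0)/P(L_0)$ is the Thom space of the normal bundle of $P(E)$. Hence a class in $A^*(P(E\oplus L_0))$ which vanishes on the section $P(L_0)$ lies in the image of $i_!$.
\end{enumerate}

\begin{lemma}[Splitting principle]\label{lem:split}
If $E\ne0$, there is $y\in Q^*(P(E))$ with $\pi_!(y)=1$. Consequently $\pi^*$ is injective on $Q^*$ and on $KO^*_G$.
\end{lemma}
\begin{proof}
Consider $\pi'\colon P(E\oplus\HH)\to Z$. The class $e(L,E)-e(\HH,E)$ vanishes on $P(\HH)$, so it equals $i_!(y)$ for some $y$, by (P2). By (P1), $\pi'_!e(L,E)=1$. Therefore $\pi_!(y)=1-e(\HH,E)\,\pi'_!(1)$, which is $1$ in $Q$.
\end{proof}

\begin{lemma}\label{lem:add}
For line bundles $L_1,L_2$ we have $e(L_1,L_2)=x(L_1)-x(L_2)$ in $Q^4(Z)$.
\end{lemma}
\begin{proof}
Put $L_3=\HH$. On $P(L_1\oplus L_2\oplus L_3)$, let $a_j=e(L,L_j)$. By (P1) and Lemma \ref{lem:Q}, we have in $Q$
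\[
\pi_!(1)=0,\qquad \pi_!(a_j)=0,\qquad \pi_!(a_ia_j)=1\quad(i\ne j).
\]
Applying (P2) twice, together with (P1), we can write
\[
a_2=\lambda_0+\lambda_1a_3+\lambda_2a_2a_3,\qquad \lambda_i\in A^*(Z).
\]
Pass to $Q$. Applying $\pi_!$ gives $\lambda_2=0$. Multiplying by $a_1$ and applying $\pi_!$ gives $\lambda_1=1$.

Note that $e(L_j,L_j)=0$, since the identity is a nowhere vanishing section. Restriction to $P(L_2)$ therefore gives $\lambda_0=-x(L_2)$. Restriction to $P(L_1)$ then gives the assertion.
\end{proof}

Let $\HP^j$ carry the trivial action, and let $L^{(j)}$ be its tautological line bundle. We write $\int_{\HP^j}$ for the Gysin map of $Z\times\HP^j\to Z$. By (P1), $\int_{\HP^j}x(L^{(j)})^i=\delta_{ij}$ in $Q$.

\begin{definition}
For a quaternionic bundle $E$ of rank $n\ge1$, put
\[
p(E)=-\int_{\HP^{n-1}}e(L^{(n-1)},E)\in Q^4(Z).
\]
\end{definition}

\begin{lemma}\label{lem:poly}
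The class $p(E)$ is additive in $E$. For a line bundle $L$ we have $p(L)=x(L)$ and
\[
e(L,E)=\sum_{j=0}^{n}x(L)^j\int_{\HP^j}e(L^{(j)},E).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split} we may assume $E=L_1\oplus\dots\oplus L_n$. By Lemma \ref{lem:add}, $e(L,E)=\prod_i(x(L)-x(L_i))$. The integral over $\HP^j$ is the $j$-th coefficient of this polynomial in $x(L)$. In particular, $p(E)=\sum_ix(L_i)$.
\end{proof}

\subsection{The inverse transformation}

We define a natural homomorphism
\[
\beta\colon KO^4_G(Z)\to Q^4(Z);\qquad [E]\mapsto p(E)+\rk(E)\,\iota[\HH].
\]
It satisfies $\beta(\alpha(x(L)))=x(L)$. Moreover $\alpha\beta=\id$, since this holds on line bundles.

\begin{lemma}\label{lem:triple}
For $\xi_1,\xi_2,\xi_3\in KO^4_G(Z)$ we have
$\beta(b\,\xi_1\xi_2\xi_3)=B\,\beta(\xi_1)\beta(\xi_2)\beta(\xi_3)$.
\end{lemma}
\begin{proof}
We may assume that $\xi_i=[L_i]$ for line bundles $L_i$. Then $b\,\xi_1\xi_2\xi_3$ is the class of $L_1\otimes_\C L_2\otimes_\C L_3$, which is quaternionic of rank $4$. For a fourth line bundle $L_0$, put
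\[
\Phi(L_0,L_1,L_2,L_3)=e(L_0,L_1\otimes_\C L_2\otimes_\C L_3).
\]
This is the Euler class of the real form of the fourfold tensor product, a representation of the simply connected group $\Sp(1)^4$. So $\Phi$ is symmetric up to sign, and Lemma \ref{lem:poly} applies to each of its four variables in turn. We obtain
\[
\Phi(L_0,\dots,L_3)=\sum_{0\le j_0,\dots,j_3\le4}\ \prod_{i=0}^3x(L_i)^{j_i}
\int_{\HP^{j_0}\times\dots\times\HP^{j_3}}\Phi(L^{(j_0)},\dots,L^{(j_3)}).
\]
The integrals are images of non-equivariant spin bordism classes which depend neither on $G$ nor on $Z$.

Both sides of the assertion are therefore obtained, through $\iota$, from universal polynomials over $KO^*(pt)$ in $x(L_1),x(L_2),x(L_3)$. The two sides always have the same image under $\alpha$. Take $G$ trivial and $Z=(\HP^N)^3$ with $N$ large. The relevant monomials are then linearly independent in KO-theory, so the two polynomials coincide.
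\end{proof}

\begin{proposition}
On finite based complexes, $\beta$ extends to a natural transformation $\widetilde{KO}{}^*_G\to\widetilde Q^*$ which is unital and multiplicative, commutes with suspension, and satisfies $\alpha\beta=\id$.
\end{proposition}
\begin{proof}
Let $s\in\widetilde Q^4(S^4)$ be the suspension of $1$. Since $s=\pm x(L^{(1)})$, we have $\beta(\alpha s)=s$. For $\xi$ of degree $n$, choose $j\ge0$ and $r\in\Z$ with $n+j-8r=4$, and put
\[
\beta(\xi)=B^{-r}\,\Sigma^{-j}\beta(b^r\Sigma^j\xi).
\]
Lemma \ref{lem:triple}, applied to external products with $\xi_2=\xi_3=\alpha s$, shows that this is independent of $j$ and $r$. So $\beta$ is unital, commutes with suspension, and satisfies $\beta(b\xi)=B\beta(\xi)$.

With $\xi_3=\alpha s$, the same lemma now says that $\beta$ preserves products of two classes of degree $4$. The general case follows by suspension and periodicity.
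\end{proof}

\begin{definition}
For a $G$-spin bundle $W$ over a finite complex $Z$, define $u(W)\in Q^0(Z)$ by $\beta(\alpha(U_W))=u(W)\,U_W$.
\end{definition}

The class $u(W)$ is natural and satisfies $u(W\oplus W')=u(W)u(W')$. It does not change if we add a trivial line or pass to the opposite spin structure.

\begin{lemma}\label{lem:good}
For quaternionic bundles $E,E'$ we have $u(\Hom(E,E'))=1$. For every $G$-spin bundle $W$ we have $u(W)^4=1$.
\end{lemma}
\begin{proof}
For the first assertion, we may assume that $E$ and $E'$ are line bundles. The section $i\colon Z=P(E)\to P(E\oplus E')$ has normal bundle $\Hom(E,E')$. By (P1) and Lemma \ref{lem:add}, $i_!(1)=x(L)-x(E')$, and this class is fixed by $\beta\alpha$. Hence $i_!(u(\Hom(E,E')))=i_!(1)$. Now apply $\pi_!$.

For the second assertion, we may assume that $W$ has rank $n\ge2$. The fourfold sum of $W$ is $\Hom(\HH,W\otimes_\R\HH)$. The two spin structures agree up to orientation, because $\Spin(n)$ is connected.
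\end{proof}

In particular, $\beta$ commutes with the Thom isomorphisms of the representations $\HH[G]^m$. Finite $G$-spectra and their maps become finite based complexes and ordinary maps after suspension by such a representation. So $\beta$ extends to a multiplicative natural transformation on finite $G$-spectra. By duality and Lemma \ref{lem:Q}, it gives $\beta\colon KO^G_*(X)\to KO^{G,geom}_*(X)$.

\begin{theorem}\label{theo:main}
For every finite group $G$ and every $G$-CW-complex $X$, the map
\[
\alpha\colon\bigl(\Omega^G_*(X)/T^G_*(X)\bigr)[\BB^{-1}]\longrightarrow KO^G_*(X)
\]
is an isomorphism, with inverse $\beta$.
\end{theorem}
\begin{proof}
Both sides are colimits over the finite subcomplexes of $X$. By duality, it suffices to treat $\alpha\colon\widetilde Q^*(Z)\to\widetilde{KO}{}^*_G(Z)$ for finite based complexes $Z$. We know that $\alpha\beta=\id$, so we have to show that $\beta$ is onto.

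Up to suspension and the Thom isomorphism of some $\HH[G]^m$, every $\MSpin_G$-cohomology class of $Z$ is a pullback of a Thom class $U_W$. By compactness we can take $W$ over a finite complex. In the next section we prove that $u(W)=1$. Hence all these classes lie in the image of $\beta$. In particular $\BB=\beta(b^{|G|+1})$, so the image also contains $\BB^{-1}$.
\end{proof}

\begin{remark}
Unlike the theorem of \cite{BOSW}, Theorem \ref{theo:main} has no analogue for compact Lie groups of positive dimension. By \cite{AH}, the identity component acts trivially on the index of every closed $G$-spin manifold. So these indices cannot generate $RO(G)$.
\end{remark}

\section{Comparison of Thom classes}\label{sec:thom}

It remains to prove that $u(W)=1$. We use a splitting principle for spin bundles, which we establish with finite and with rational coefficients.

For finite complexes $Z,Y$ and a coefficient group $\Lambda$, put
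\[
\{Z,Y;\Lambda\}=KO^0_G(Z_+\wedge DY_+;\Lambda).
\]
We omit $\Lambda$ if it is $\Z$. This group is covariant in $Y$, and a map $f\colon Z\to Y$ defines a class $[f]$ in it. For $y\in Q^0(Y)$ and $w\in\{Z,Y\}$, let $\langle y,w\rangle\in Q^0(Z)$ be the slant product of $y$ with $\beta(w)$. This pairing is biadditive, and
\[
\langle y,[f]\rangle=f^*y,\qquad \langle y,h_*w\rangle=\langle h^*y,w\rangle.
\]

The following is proved in Appendix \ref{app:dirac}.

\begin{proposition}\label{prop:transfer}
Let $W$ be a $G$-spin bundle of rank $8k>0$ over a finite complex $Z$, and let $\Lambda$ be $\Z/n$ or $\Q$. There are maps of finite complexes
$Z\xleftarrow{q}Z'\xrightarrow{f}Y$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $Y$ is a product of projective spaces of quaternionic $G$-representations.
\item $q^*W\cong f^*W_Y$ as $G$-spin bundles, where $W_Y$ is, up to orientation, a sum of bundles $\Hom(L,L')$.
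\item There is $\zeta\in\{Z,Z';\Lambda\}$ with $q_*\zeta=[\id_Z]$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{theo:thom}
For every $G$-spin bundle $W$ over a finite complex $Z$, we have $u(W)=1$.
\end{theorem}
\begin{proof}
Put $y(W)=u(W)-1$. We may assume that $W$ has rank $8k>0$. In the situation of Proposition \ref{prop:transfer}, Lemma \ref{lem:good} gives $y(W_Y)=0$, and hence $q^*y(W)=0$.

\emph{Step 1: $y(W)$ is a torsion element.} Take $\Lambda=\Q$. After clearing denominators, we obtain $\zeta\in\{Z,Z'\}$ with $q_*\zeta=m[\id_Z]$ for some $m>0$. Then $m\,y(W)=\langle q^*y(W),\zeta\rangle=0$.

\emph{Step 2: for each $n\ge1$ there are a finite complex $K$, a $G$-spin bundle $W_K$ over $K$ and a class $w\in\{Z,K\}$ such that}
\[
y(W)=n\,\langle y(W_K),w\rangle.
\]
The groups $KO^*_G(Z)$ are finitely generated and periodic, so some integer $t>0$ annihilates all their torsion. Apply Proposition \ref{prop:transfer} with $\Lambda=\Z/nt$.

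By the quaternionic projective bundle theorem, $KO_G\wedge DY_+$ is a finite sum of shifted copies of $KO_G$, and so is its dual module $KO_G\wedge Y_+$. Hence $KO^*_G(Z_+\wedge DY_+)$ is a sum of shifted copies of $KO^*_G(Z)$, and $t$ annihilates its torsion too. The Bockstein of the mod $n$ reduction of $f_*\zeta$ is $t$ times the Bockstein of $f_*\zeta$, so it vanishes. This reduction therefore lifts to an integral class $\zeta'\in\{Z,Y\}$.

Let $K$ be the double mapping cylinder of $q$ and $f$, with inclusions $i\colon Z\to K$ and $i'\colon Y\to K$. The bundles $W$ and $W_Y$ glue to a $G$-spin bundle $W_K$. Since $i'f\simeq iq$, the class $[i]-i'_*\zeta'$ has trivial reduction mod $n$. So it equals $nw$ for some $w\in\{Z,K\}$, and
\[
y(W)=\langle y(W_K),[i]\rangle=n\langle y(W_K),w\rangle+\langle y(W_Y),\zeta'\rangle=n\langle y(W_K),w\rangle.
\]

\emph{Step 3.} The element $y(W)$ is annihilated by $m$ and is divisible by $m$. Hence $y(W)^2=0$. By Lemma \ref{lem:good},
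\[
1=u(W)^4=1+4\,y(W).
\]
Thus $4\,y(W)=0$ for every $G$-spin bundle over every finite complex, in particular for the bundles $W_K$. Step 2 with $n=4$ now gives $y(W)=\langle4\,y(W_K),w\rangle=0$.
\end{proof}

This completes the proof of Theorem \ref{theo:main}.

\section{Invariant metrics of positive scalar curvature}\label{sec:psc}

Let $1\to\Pi\to\Gamma\to G\to1$ be an extension of countable groups, and let $\F$ be the family of subgroups of $\Gamma$ which meet $\Pi$ trivially. We call a proper cocompact $\Gamma$-spin manifold without boundary \emph{admissible} if $\Pi$ acts freely on it.

Put $X=E_\F\Gamma/\Pi$. Dividing by $\Pi$ turns an admissible manifold into a closed $G$-spin manifold over $X$, and every such manifold arises in this way. It also identifies $KO^\Gamma_*(E_\F\Gamma)$ with $KO^G_*(X)$.

\begin{definition}
Let $\Pos(\Gamma,\Pi)\subset KO^\Gamma_*(E_\F\Gamma)$ consist of the classes $b^j[N]$, where $j\in\Z$ and $N$ is an admissible manifold with an invariant metric of positive scalar curvature.
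\end{definition}

This is a graded subgroup, since we can adjust dimensions by multiplying $N$ with $B$.

For a closed connected $G$-spin manifold $M$, we take $\Pi=\pi_1(M)$. We let $\Gamma$ be the \emph{orbifold fundamental group}, whose elements are the elements of $G$ together with a lift to the universal cover $\widetilde M$. Then $\widetilde M$ is admissible.

We need the following special case of Hanke's bordism theorem \cite[Theorem A]{Ha}. Let $W$ be a compact connected oriented $G$-bordism from $N$ to $M$, of dimension at least $6$, in which the fixed set of each $g\ne1$ has codimension at least $3$. Assume that the inclusion of the free part of $M$ into the free part of $W$ is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. If $N$ has an invariant metric of positive scalar curvature, then so has $M$.

\begin{proposition}\label{prop:bordism}
Let $M$ be a closed connected $G$-spin manifold with $[\widetilde M]\in\Pos(\Gamma,\Pi)$. Then $M\times\BB^k$ has an invariant metric of positive scalar curvature for some $k$.
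\end{proposition}
\begin{proof}
Write $[\widetilde M]=b^j[N]$ as in the definition. By Theorem \ref{theo:main}, some $M'=M\times\BB^k$ is bordant over $X$ to a disjoint union of total spaces of projective bundles and of a product of $N/\Pi$ with a closed $G$-manifold. All these manifolds have invariant metrics of positive scalar curvature. For the bundles, choose an invariant connection and shrink the fibres.

Let $W$ be the bordism. After one more multiplication with $\BB$, all fixed sets in $M'$ and $W$ have codimension at least $8$. So the inclusions of the free parts $M'_0\subset M'$ and $W_0\subset W$ induce isomorphisms on $\pi_i$ for $i\le2$. In particular $\pi_1(M_0'/G)=\Gamma$, and the classifying map of $M'_0/G$ extends to a map from the spin manifold $W_0/G$ to $B\Gamma$.

As usual, finitely many surgeries on spheres of dimension at most $2$ in the interior of $W_0/G$ make the inclusion of $M'_0/G$ bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. These surgeries lift to equivariant surgeries on $W$, and Hanke's theorem applies.
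\end{proof}

The next result is trivial if $\Pi$ is torsion free, since then $E_\F\Gamma$ is the classifying space $\underline E\Gamma$ for proper actions. The general case is proved in Appendix \ref{app:torsion}.

\begin{proposition}\label{prop:kernel}
The kernel of $KO^\Gamma_*(E_\F\Gamma)\to KO^\Gamma_*(\underline E\Gamma)$ is contained in $\Pos(\Gamma,\Pi)$.
\end{proposition}

Let $C^*\Gamma$ be the reduced or the maximal real group $C^*$-algebra, and let $\mu\colon KO^\Gamma_*(\underline E\Gamma)\to KO_*(C^*\Gamma)$ be the assembly map.

\begin{theorem}\label{theo:psc}
Let $G$ be a finite group, and let $M$ be a closed connected $G$-spin manifold of dimension $n$ with orbifold fundamental group $\Gamma$. Each of the following statements implies the next.
\begin{enumerate}[\rm(a)]
\item $[\widetilde M]=0$ in $KO_n^\Gamma(\underline E\Gamma)$.
\item For some $k$, the manifold $M\times\BB^k$ has a $G$-invariant metric of positive scalar curvature.
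\item The index $\mu[\widetilde M]\in KO_n(C^*\Gamma)$ vanishes.
\end{enumerate}
If $\mu$ is injective, all three are equivalent.
\end{theorem}
\begin{proof}
By Propositions \ref{prop:kernel} and \ref{prop:bordism}, (a) implies (b). If (b) holds, the index of $\widetilde M\times\BB^k$ vanishes by the Lichnerowicz argument, compare \cite{RW}. By Lemma \ref{lem:bott}, this index is $b^{k(|G|+1)}\mu[\widetilde M]$.
\end{proof}

For finite $\Gamma$ the assembly map is an isomorphism, and we obtain the following.

\begin{corollary}
Let $M$ be a closed simply connected $G$-spin manifold of dimension $n$. Then $M\times\BB^k$ has a $G$-invariant metric of positive scalar curvature for some $k$ if and only if the equivariant index of $M$ in $KO_n(\R[G])$ vanishes. The same holds if $\pi_1(M)$ is finite, with $\R[\Gamma]$ in place of $\R[G]$.
\end{corollary}

\begin{remark}
For trivial $G$, Theorem \ref{theo:psc} is the theorem of Stolz \cite{St2}. For non-trivial $G$, the action on $\BB$ is used twice: it gives transversality, and it removes fixed sets of codimension $2$. We do not know whether $\BB$ can be replaced by $B$ when the action on $M$ is effective and has no fixed sets of codimension $2$.
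\end{remark}

\appendix

\section{Equivariant transversality}\label{app:trans}

It is classical that equivariant transversality can be achieved when the tangent representations are large enough, see \cite{Wa}. We prove the version we need.

\begin{lemma}\label{lem:trans}
Let $\xi$ be a smooth $G$-vector bundle over a $G$-manifold $N$, and let $j\colon\xi\to TN$ be an injective $G$-bundle map. Let $s$ be a smooth $G$-section with compact zero set, and assume that $ds\circ j=\id$ at the zeros in $\partial N$. Then $s$ can be changed on a compact subset of the interior of $N$ to a $G$-section which is transverse to the zero section.
\end{lemma}
\begin{proof}
Choose invariant metrics and an invariant connection. Let $\xi_x^\perp\subset\xi_x$ be the orthogonal complement of the $G_x$-fixed vectors. Call a $G$-section $\sigma$ \emph{positive} at $x$ if
\[
\langle\nabla_{jv}\sigma,v\rangle>0\qquad\text{for all }0\ne v\in\xi_x^\perp.
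\]
The union of the spaces $\xi_x^\perp$ is closed in $\xi$. So positivity is an open condition on $x$ and on the $1$-jet of $\sigma$. An invariant function $\rho$ satisfies $d\rho(jv)=0$ for $v\in\xi^\perp_x$. So positivity is preserved when sections are patched by an invariant partition of unity.

Choose a relatively compact invariant open neighbourhood $U$ of the zero set, such that $s$ is positive on $\overline U\cap\partial N$. Near an interior point $x\in\overline U$, use a linear chart and an equivariant trivialization to view the adjoint $j_x^*$ as a local $G_x$-section $t_x$ which vanishes at $x$. For large $c$, the section $s+ct_x$ is positive at $x$. On a small neighbourhood of $x$ it is then positive and arbitrarily close to $s$.

Extend these local sections equivariantly and patch them, using $s$ itself near $\partial N$ and outside $\overline U$. We obtain a section $s'$ which is positive on $\overline U$ and has all its zeros in $U$.

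Choose finitely many $G$-sections $\sigma_l$ whose values span $\xi_x^{G_x}$ for every $x\in\overline U$. Choose an invariant function $\rho\ge0$ with compact support in $U\setminus\partial N$ which is positive at all non-transverse zeros of $s'$. By Sard's theorem, there are arbitrarily small $a_l\in\R$ such that $s''=s'+\rho\sum a_l\sigma_l$ has the following property: for each subgroup $H$, its restriction to $\{x\mid G_x=H\}$ is a transverse section of $\xi^H$.

For small $a_l$, the section $s''$ is still positive on $\overline U$. At a zero $x$, the image of $ds''$ therefore contains both $\xi_x^{G_x}$ and $\xi^\perp_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:PT}]
A class in $\MSpin^G_*(X)$ is represented by a map from a representation sphere to the smash product of a Thom space with $X_+$. Removing the preimage of the base point leaves an open subset $N$ of a spin representation. It comes with a $G$-spin bundle $\xi$, a section $s$ with compact zero set, and a map $N\to X$.

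The class depends only on the germ of these data at the zero set, and it is invariant under compactly supported changes of $s$. So we may assume that $\xi$ and $s$ are smooth and that $\xi$ embeds in $N\times\R[G]^k$. By Lemma \ref{lem:bott}, over $N\times\BB^k$ there is an injective bundle map $j_1\colon\xi\to T\BB^k$. Lemma \ref{lem:trans} makes the pulled back section transverse. Its zero set is a closed $G$-spin manifold which represents the given class times $\BB^k$. This proves surjectivity.

Now let $M\to X$ have trivial image in $\MSpin^G_*(X)$. A null-homotopy gives data $(N,\xi,s)$ as above, where $\partial N$ is a tubular neighbourhood of $M$ and $s$ is the tautological section on a collar. On the collar, the normal directions of $M$ give a bundle map $j_0\colon\xi\to TN$ with $ds\circ j_0=\id$ at the zeros.

Let $\rho$ be an invariant function which is supported in the collar and equals $1$ near $\partial N$. Over $N\times\BB^k$, the map $j=\rho j_0+(1-\rho)j_1$ is injective, since $j_0$ and $j_1$ take values in complementary summands. Lemma \ref{lem:trans} gives a null-bordism of $M\times\BB^k$ over $X$. This proves injectivity.
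\end{proof}

\section{Dirac induction and the splitting of spin bundles}\label{app:dirac}

In this appendix, KO-theory is graded modulo $8$. Put $r=4k$ and
\[
H=\Spin(8k),\qquad H'=\Spin(4)^{2k}=\Sp(1)^r.
\]
Let $\phi\colon H'\to H$ be the block sum homomorphism. Its kernel $C$ is finite and central, and contains $(-1,\dots,-1)$. It maps a maximal torus $T'$ of $H'$ onto a maximal torus $T$ of $H$. Let $L_1,\dots,L_r$ be the defining representations of the factors of $H'$.

\subsection{Dirac induction}

The tangent representation of $H/\phi(H')$ is a sum of tensor products $\R^4\otimes\R^4$. It is spin, and its dimension is divisible by $8$. Taking $C$-invariants and then applying the Gysin map of $H/\phi(H')$ gives a stable natural transformation
\[
\tau\colon KO^*_{G\times H'}(-)\to KO^*_{G\times H}(-)
\]
on compact $G\times H$-spaces. It is linear over $KO^*_{G\times H}(-)$. In the same way, complex K-theory gives $\tau\colon R(H')\to R(H)$.

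All representations of $H$ are real, so $R(H)=RO(H)$. We embed $R(H')=\Z[L_1,\dots,L_r]$ in $KO^*_{H'}(pt)$, with each $L_i$ in degree $4$. The two maps $\tau$ agree on this subring. In degree $0$ this holds because complexification is injective. In degree $4$ both maps vanish, because $(-1,\dots,-1)$ acts by $-1$.

We call an extension of commutative rings $R\subset R'$ \emph{Frobenius} with respect to an $R$-linear form $\lambda\colon R'\to R$ if $R'$ is finitely generated projective over $R$ and the pairing $\lambda(aa')$ is perfect. This property is preserved by composition and base change.

\begin{lemma}\label{lem:frob}
The extension $R(H)\subset R(H')$ is Frobenius with respect to $\tau$.
\end{lemma}
\begin{proof}
For a simply connected compact group $H$, the ring $R(T)$ is free over $R(H)$ \cite{Ste}. It is Frobenius with respect to the Dirac induction
\[
d_H(e^\lambda)=\sum_w\operatorname{sgn}(w)e^{w\lambda}\Big/\sum_w\operatorname{sgn}(w)e^{w\rho},
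\]
by \cite[Proposition 1.6]{KL}. The same holds for $H'$. The extension $R(T)\subset R(T')$ is Frobenius with respect to the projection $\sigma$ onto the $C$-invariants. By transitivity of Dirac induction, $\tau\circ d_{H'}=\pm d_H\circ\sigma$.

As a direct summand of $R(T')$, the module $R(H')$ is finitely generated projective over $R(H)$. The map $R(H')\to\Hom_{R(H)}(R(H'),R(H))$ given by $\tau$ becomes an isomorphism after applying $\Hom_{R(H')}(R(T'),-)$, because the pairings of $d_{H'}$ and of $\tau\circ d_{H'}$ are perfect. Since $R(T')$ is free over $R(H')$, it is itself an isomorphism.
\end{proof}

\begin{lemma}\label{lem:lift}
If $h\in H$ satisfies $h^d=1$, then $h$ is conjugate to $\phi(h')$ for some $h'\in H'$ with $h'^d=1$.
\end{lemma}
\begin{proof}
We have $T=\R^r/D_r$, where $D_r\subset\Z^r$ is the lattice of vectors with even coordinate sum. Likewise $T'=\R^r/(D_2)^{r/2}$. Up to conjugation, $h$ is the class of $v/d$ with $v\in D_r$. The number of odd coordinates of $v$ is even, and $r$ is even. So a permutation of the coordinates, which is an element of the Weyl group, moves $v$ into $(D_2)^{r/2}$.
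\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}

Let $P\to Z$ be the principal $H$-bundle of $W$, so that $KO^*_{G\times H}(P)=KO^*_G(Z)$. Put
\[
R=KO^0_G(Z)\oplus KO^4_G(Z),\qquad R'=R\otimes_{R(H)}R(H').
\]
These commutative rings are finitely generated as abelian groups. By Lemma \ref{lem:frob}, $R\subset R'$ is Frobenius with respect to $\tau$. The natural ring homomorphism $R'\to KO^*_{G\times H'}(P)$ commutes with $\tau$.

Let $V_i=\Hom(L_i,\HH[G]^2)$, a spin representation of $G\times H'$. Every irreducible representation of $H'$ is real or quaternionic, so
\[
KO^*_{G\times H'}(pt)=KO^*_G(pt)[L_1,\dots,L_r].
\]
The Euler class of $V_i$ therefore defines an element $e_i\in R'$ of degree $0$.

\begin{lemma}\label{lem:primes}
Every prime ideal of $R$ lies under a prime ideal of $R'$ which contains $e_1,\dots,e_r$.
\end{lemma}
\begin{proof}
For $g\in G$ and $z\in Z^g$, the trace of $g$ on the complex fibre at $z$ is a ring homomorphism $\chi\colon R\to\C$. Let $\nu$ be the automorphism of $R$, and of $R'$, which is $1$ in degree $0$ and $-1$ in degree $4$. An element killed by all $\chi$ and all $\chi\nu$ restricts to zero on every orbit, and so it is nilpotent. There are only finitely many such homomorphisms. Hence every prime of $R$ contains the kernel of one of them.

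By the going-up theorem, and since $\nu e_i=e_i$, it suffices to extend each $\chi$ to a homomorphism $R'\to\C$ which kills all $e_i$.

Let $d$ be the order of $g$. On the fibre $P_z$, the element $g$ acts through some $h\in H$ with $h^d=1$, and on $R(H)$ the homomorphism $\chi$ is evaluation at $h$. Choose $h'$ as in Lemma \ref{lem:lift}, and extend $\chi$ by evaluating $R(H')$ at $h'$. The value on $e_i$ is the character of the Euler class of $V_i$ at $(g,h')$. Every $d$-th root of unity is an eigenvalue of $g$ on $\C[G]$. So $(g,h')$ fixes a non-zero vector of $V_i$, and this character value is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Put $\Lambda'=\Z/n^2$ if $\Lambda=\Z/n$, and $\Lambda'=\Q$ if $\Lambda=\Q$. Then KO-groups with coefficients in $\Lambda$ are $\Lambda'$-modules.

The ring $R'\otimes\Lambda'$ is Artinian. Let $\epsilon$ be the idempotent belonging to those local factors in which all $e_i$ are nilpotent, and choose $N\ge1$ with $e_i^N\epsilon=0$ for all $i$. The module $\epsilon(R'\otimes\Lambda')$ is projective over $R\otimes\Lambda'$, and the pairing of $\tau$ is perfect on it. By Lemma \ref{lem:primes}, it is non-zero at every maximal ideal. So its image under $\tau$ lies in no maximal ideal, and there is an element $\eta=\epsilon\eta$ with $\tau(\eta)=1$.

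The group $H'$ acts freely on $S=\prod_iS(V_i^N)$. Put
\[
Z'=(P\times S)/H',\qquad Y=S/H'=P(\HH[G]^{2N})^r,\qquad W_Y=S\times_{H'}\R^{8k},
\]
and let $q$ and $f$ be the projections. Properties (i) and (ii) hold by construction.

Regard $\eta$ as a class in $KO^*_{G\times H'}(P;\Lambda)$. It is killed by $e_1^N$. By the Gysin sequence, it is the pushforward of a class on $P\times S(V_1^N)$. Multiplying this class by $\epsilon$ does not change its pushforward, and the product is killed by $e_2^N$. Continuing in this way, we find
\[
\xi\in KO^*_{G\times H'}(P\times S;\Lambda)=KO^*_G(Z';\Lambda)\qquad\text{with}\qquad\tau(\pr_!\xi)=1,
\]
where $\pr\colon P\times S\to P$ is the projection. We may take $\xi$ homogeneous.

For a finite $G$-spectrum $X$, define
\[
\theta\colon KO^0_G(Z'_+\wedge X)\to KO^0_G(Z_+\wedge X;\Lambda);\qquad w\mapsto\tau(\pr_!(\xi w)).
\]
This is natural in $X$, and $\theta\circ q^*$ is the change of coefficients. Take $X=DZ'_+$ and put $\zeta=\theta[\id_{Z'}]$. By naturality,
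\[
q_*\zeta=\theta[q]=\theta(q^*[\id_Z])=[\id_Z].
\]
This proves (iii).
\end{proof}

\section{Torsion in the fundamental group}\label{app:torsion}

We prove Proposition \ref{prop:kernel}, first for finite groups $\Gamma$ and then in general.

\subsection{Finite groups}

Let $\Gamma$ be finite, and let $x$ lie in the kernel. By Theorem \ref{theo:main}, $x=b^j[N]$ for an admissible manifold $N$. Multiplying $N$ with $\BB_\Gamma$ changes its class only by a power of $b$. After doing so, surgeries on the free part make $N$ connected and simply connected, without changing its class.

The index of $N$ in $KO^\Gamma_*(pt)$ vanishes. Apply Proposition \ref{prop:bordism} to $N$, with $\Gamma$ in the role of $G$. It gives an invariant metric of positive scalar curvature on some $N\times\BB_\Gamma^k$. This manifold is admissible, so $x\in\Pos(\Gamma,\Pi)$.

\subsection{The general case}

Let $H\subset\Gamma$ be a finite subgroup with centralizer $C(H)$. Let $F$ be a closed stably framed manifold with a principal $C(H)$-bundle $\hat F$. The construction
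\[
N\mapsto F\cdot N=\Gamma\times_{C(H)\times H}(\hat F\times N)
\]
induces a map from the long exact $KO^H$-homology sequence of $E_\F H\to pt$ to the long exact $KO^\Gamma$-homology sequence of $E_\F\Gamma\to\underline E\Gamma$. Denote the relative groups in these sequences by $\mathcal R(H)$ and $\mathcal R(\Gamma)$. Using a product metric with $N$ scaled down, we see that the construction maps $\Pos(H,H\cap\Pi)$ into $\Pos(\Gamma,\Pi)$.

We use two consequences of L\"uck's equivariant Chern character \cite{Lu}. First, $KO^\Gamma_*(\underline E\Gamma)\otimes\Q$ is spanned by the products $F\cdot a$ with $H$ finite and $a\in KO^H_*(pt)$. Second, $KO^\Gamma_*(E_\F\Gamma)\to KO^\Gamma_*(\underline E\Gamma)$ is rationally injective. It follows that $\mathcal R(\Gamma)\otimes\Q$ is spanned by the products $F\cdot a$ with $a\in\mathcal R(H)$.

Fix a prime $p$, and localize all groups at $p$. For a finite group $K$, let $O^p(K)$ be the smallest normal subgroup of $p$-power index. By Dress \cite{Dr}, the $p$-local Burnside ring of a finite subgroup $H\subset\Gamma$ contains an idempotent $e_H$ whose mark at $K\subset H$ is $1$ if $O^p(K)\cap\Pi=1$, and $0$ otherwise. These idempotents are compatible with restriction and conjugation.

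For a cocompact proper $\Gamma$-CW-complex $Y$, consider the ring $KO^0_\Gamma(Y)$ of \cite{LO}. Classes which vanish on all orbits are nilpotent, and idempotents lift uniquely modulo nilpotent elements. Induction over the cells with the Mayer--Vietoris sequence therefore gives a unique idempotent $e\in KO^0_\Gamma(Y)$ which restricts to $e_H$ on each orbit $\Gamma/H$.

Cap product with $e$ is a natural idempotent operator on the $KO^\Gamma$-homology of proper pairs. By uniqueness, it is the identity on $KO^\Gamma_*(E_\F\Gamma)$, and it satisfies $e(F\cdot a)=F\cdot e_Ha$.

\begin{lemma}\label{lem:rational}
The groups $e_H\mathcal R(H)$ and $e\mathcal R(\Gamma)$ are rational vector spaces.
\end{lemma}
\begin{proof}
It suffices to show that the homology theory
\[
Y\mapsto e\,KO^\Gamma_*(Y,Y\times E_\F\Gamma;\Z/p)
\]
vanishes on the proper orbits $\Gamma/H$. There it is the homotopy of the $H$-spectrum $e_H(KO_H\wedge\widetilde E\F)/p$. We check that the geometric $K$-fixed points of this spectrum vanish for every $K\subset H$.

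This is clear if $K\in\F$. If $K\notin\F$ has order prime to $p$, then $e_H$ has mark $0$ at $K$.

Finally, suppose that $p$ divides $|K|$. Let $a\in RO(K)$ be the Euler class of two copies of $\HH[K]/\HH$. Its character is $|K|^4$ on elements which generate $K$, and $0$ on all others. Thus $a^2=|K|^4a$. Since $a$ is invertible in the geometric $K$-fixed points of $KO_H$, so is $p$.
\end{proof}

Now let $x$ lie in the kernel, so that $x=\partial y$ with $y\in\mathcal R(\Gamma)$. Then $x=ex=\partial(ey)$. By Lemma \ref{lem:rational} and the rational spanning statement, $ey$ is a finite sum of products $F_i\cdot a_i$ with $a_i\in e_{H_i}\mathcal R(H_i)$. Hence
\[
x=\sum_i\pm F_i\cdot\partial a_i.
\]
By the finite case, $\partial a_i$ lies in the $p$-localization of $\Pos(H_i,H_i\cap\Pi)$. So $x$ lies in the $p$-localization of $\Pos(\Gamma,\Pi)$. As this holds for every prime $p$, we conclude that $x\in\Pos(\Gamma,\Pi)$. \qed

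\end{document}
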